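# The Gross–Kudla conjecture, and a Gross–Zagier formula beyond the Heegner range

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Gross and Kudla that the central derivative of the triple product $L$-function of three weight two newforms is the height of a modified diagonal cycle. The formula holds over $\mathbb Q$ for arbitrary levels and characters, with its exact constant. We deduce a Gross–Zagier formula for the Rankin–Selberg $L$-functions studied by Ichino and Prasanna, for which Heegner cycles do not exist.

## 1. Results

### 1.1. Statements

Let $\sigma_1,\sigma_2,\sigma_3$ be the unitary automorphic representations of three weight two newforms whose characters have trivial product. Put $\Pi=\sigma_1\otimes\sigma_2\otimes\sigma_3$ and $L(s,\Pi,\mathrm{Ad})=\prod_iL(s,\sigma_i,\mathrm{Ad})$. Assume that the degree eight $L$-function $L(s,\Pi)$ has root number $-1$.

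The archimedean root number is $-1$. Hence the product $D$ of the primes with local root number $\varepsilon_p=-1$ is the discriminant of an indefinite quaternion algebra $B$. We allow $D=1$. Let $\nu$ be the reduced norm, $G=B^\times$, and $K=\widehat O_B^\times$ for a maximal order $O_B$. We also write $\sigma_i$ and $\Pi$ for Jacquet–Langlands transfers.

By Prasad [P], $\Pi_p$ has a nonzero linear form invariant under the diagonal $B_p^\times$, unique up to scalars. It has none for the other quaternion algebra over $\mathbb Q_p$.

Let $S$ be a finite set of primes containing those where some $\sigma_i$ ramifies, and let $U=U_SK^S$ be a level. We use the following notation.

* $X_U/\mathbb Q$ is the compactified Shimura curve, and $d_U$ is its hyperbolic area divided by $2\pi$.
* $\xi$ is the Hodge class, normalized to have degree one on each geometric component.
* $\Delta_U\in\mathrm{CH}^2(X_U^3)_{\mathbb Q}$ is the Gross–Schoen modified diagonal based at $\xi$ [GS]. It is homologically trivial.

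We regard $t\in\mathrm{End}(\Pi^U)$ as an element of $\mathrm{End}(\mathrm{Jac}\,X_U)_{\mathbb C}^{\otimes3}$ that kills the other isotypic components. Define
$$\mathrm{ht}(t)=\langle t\Delta_U,\Delta_U\rangle,\qquad \alpha(t)=\int_{G(\mathbb Q_S)/\mathbb Q_S^\times}\mathrm{tr}\big(\Pi_S(h,h,h)\,t\big)\,dh .$$
The pairing is the Beilinson–Bloch height over $\mathbb Q$, and the image of $K_S$ has volume one. The $\sigma_i$ are tempered, so $\alpha$ converges. It is nonzero for small $U$ [SV, Theorem 6.4.1]. Let $\varphi$ be Euler's function.

**Theorem A.** For every $t\in\mathrm{End}(\Pi^U)$,
$$\mathrm{ht}(t)=\frac{12}{\varphi(D)\,d_U}\cdot\frac{\zeta^S(2)^2\,(L^S)'(\tfrac12,\Pi)}{L^S(1,\Pi,\mathrm{Ad})}\cdot\alpha(t).$$

**Corollary B** ([GK, Conjecture 13.2]). Let $f_1,f_2,f_3$ be newforms on $\Gamma_0(N)$, where $N$ is squarefree with $r$ prime factors. Suppose that $L(F,s)=L(f_1\times f_2\times f_3,s)$ has sign $-1$. Let $\Delta_F$ be the $F$-component of the modified diagonal on the Shimura curve of discriminant $D$ and Eichler level $N/D$. Then
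$$L'(F,2)=\frac{\|\omega_{f_1}\|^2\|\omega_{f_2}\|^2\|\omega_{f_3}\|^2}{2\pi N\,2^r}\,\langle\Delta_F,\Delta_F\rangle,\qquad \|\omega_f\|^2=8\pi^2\!\int_{X_0(N)}|f|^2dx\,dy .$$

**Corollary C.** Let $A_1,A_2,A_3$ be elliptic curves over $\mathbb Q$. If $L(H^1(A_1)\otimes H^1(A_2)\otimes H^1(A_3),s)$ has a simple zero at $s=2$, then $\mathrm{CH}^2(A_1\times A_2\times A_3)$ contains a homologically trivial class of infinite order.

**Theorem D.** Let $f$ be a weight two newform with trivial character. Let $\chi$ be a Hecke character of an imaginary quadratic field $E$, trivial on $\mathbb A^\times$, with $\chi_\infty(z)=\bar z/z$. Assume that $L(s,f,\chi)$ has sign $-1$. Then there are a finite order character $\mu$ with $L(\frac12,f,\mu)\ne0$, and CM representations $\sigma_2,\sigma_3$, such that for $\Pi=\sigma_f\otimes\sigma_2\otimes\sigma_3$ and all $t$,
$$\mathrm{ht}(t)=\frac{12\,\zeta^S(2)^2L^S(\frac12,f,\mu)\,\alpha(t)}{\varphi(D)\,d_U\,L^S(1,\Pi,\mathrm{Ad})}\cdot(L^S)'(\tfrac12,f,\chi).$$
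If $f$ has no CM, then $t\Delta_U$ lies in the Chow group of a sum of copies of the rank four motive $M(f)\otimes M(\chi)$. In particular, this Chow group is nonzero if $L'(\frac12,f,\chi)\neq0$.

Corollary C and the last assertion are cases of the Beilinson–Bloch conjecture. Neither requires a ramification hypothesis.

### 1.2. Previous work

Gross and Kudla stated their conjecture in 1992. Gross and Schoen [GS] constructed the height, and S. Zhang [Z] expressed it as a triple intersection number.

Yuan, Zhang and Zhang [YZZ] formulated the conjecture for general level and reduced it to a comparison of kernel functions. They made the comparison at infinity and at primes of good reduction, and obtained partial results under restrictions on the ramification. More recently, He and Zhu [HZ] computed intersections at odd squarefree level, and Chen and Zhu [CZ] proved the full arithmetic Siegel–Weil formula at level one. The height formula itself has remained a conjecture; see for example [Q].

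The known Gross–Zagier formulas for $L(s,f,\chi)$, up to Liu's recent general one [Liu], require the weight of $\chi$ to be smaller than that of $f$. In the opposite range, Castella and Do [CD] obtained Selmer classes from diagonal cycles with two CM forms, and we borrow this factorization. Ichino and Prasanna [IP] proved the automorphic input for a $p$-adic formula in the setting of Theorem D. Theorem D gives a formula for the complex derivative. Our cycles differ from theirs, and we do not prove their $p$-adic formula.

### 1.3. Method

We follow Gross–Kudla and [YZZ] in comparing triple intersections with the derivative of a Siegel Eisenstein series, using regularly supported test functions.

The main new result is Proposition 3: after applying suitable Hecke operators, the local height vanishes at every bad prime, for arbitrary level. Li and Liu [LL] use Hecke operators in this way at split places of unitary groups. Our mechanism is different. We write the local height as the mass of a measure on a Berkovich space and average the measure over a definite quaternion algebra. Near each point the average is a trilinear period, which vanishes by Prasad's theorem. No bad intersection multiplicity is computed.

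Section 5 treats the archimedean place, including the cusps. Section 6 determines the constant.

## 2. Reduction to local heights

### 2.1. One test element suffices

For $t_i\in\mathrm{End}(\mathrm{Jac}\,X_U)$, pull back the canonically metrized Poincaré bundle by $(P,Q)\mapsto(t_i(P-\xi),Q-\xi)$. Call the result $\bar L(t_i)$. Its sign is chosen so that the identity gives the diagonal minus $\xi\times X_U+X_U\times\xi$. Zhang's theorem [Z, Theorem 2.3.5], applied to pairs of geometric components, states that
$$\mathrm{ht}(t_1\otimes t_2\otimes t_3)=\bar L(t_1)\cdot\bar L(t_2)\cdot\bar L(t_3).\tag{1}$$

Under a change of level of degree $n$, the class $\bar L(t_i)$ becomes $1/n$ times its pullback. So $d_U\,\mathrm{ht}$ is independent of $U$ and defines a linear form on $\Pi_S\otimes\widetilde\Pi_S$. This form is invariant under $G(\mathbb Q_S)^2$, which acts by automorphisms on the tower of surfaces $X_U\times X_{U'}$. By Prasad's theorem it is a multiple of $\alpha$.

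The right side of Theorem A is independent of $S$ [I, Lemma 2.2]. We may therefore assume $2,3,11\in S$, and it suffices to treat one $t$ with $\alpha(t)\neq0$.

**Lemma 1.** There are $x=(x_1,x_2,x_3)\in K_S^3$ and an integer $N$, whose set of prime divisors is $S$, with the following properties. Put $U=\{k\in K:k\equiv1\bmod N\}$ and $y_i=x_1^{-1}x_i$. Then $\alpha(\Pi(x)|_{\Pi^U})\ne0$, and
$$\mathrm{ord}_p\,\nu(y_2y_3-y_3y_2)<\mathrm{ord}_pN\qquad(p\in S).\tag{2}$$

*Proof.* We work at one prime and use an idea of Ichino and W. Zhang [IZ]. Let $l$ be the invariant form. Then $\int\langle\Pi(h)v,w\rangle dh=c\,l(v)\overline{l(w)}$ with $c\ne0$. Hence
$$\alpha(\Pi(\phi))=c\sum_el(\Pi(\phi)e)\overline{l(e)},$$
where $e$ runs over an orthonormal basis. This distribution on $K_p^3$ is nonzero on the indicator function of a small subgroup.

Choose $v$ with $l(v)=1$. Integrating successively gives
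$$\iint\langle\Pi(h_1)\Pi(\phi)\Pi(h_2)v,v\rangle\,dh_1dh_2=c\,\alpha(\Pi(\phi)).$$
Tempered matrix coefficients are bounded by multiples of Harish-Chandra's function $\Xi$. This function is integrable on the diagonal modulo the centre, and $\int_{K_p^3}\Xi(h_1kh_2)dk=\Xi(h_1)\Xi(h_2)$. By Fubini, our distribution is given by an $L^1$ function.

The locus $\nu(y_2y_3-y_3y_2)=0$ has measure zero. So the distribution is nonzero on some function supported away from this locus. Decompose that function into cosets of a sufficiently small congruence subgroup. One of the cosets has the required properties. ∎

Fix these data. Write $X=X_U$ and $d=d_U$, and let $Y$ be the complement of the cusps. Then $d=\varphi(D)[K:U]/12$.

**Lemma 2.** Let $p^n\,\|\,N$.

1. The elements $y_2,y_3$ do not commute modulo $p^n$. If $p\nmid D$, they have no common fixed point in $\mathbb P^1(\mathbb Z/p^n)$.
2. If $b_i\in kx_iU_pk'$ with $k,k'\in K_p$, then the Gram matrix $T(b_1,b_2,b_3)$ of $\nu$ is nonsingular.

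*Proof.* A common fixed point would give a primitive vector killed by $y_2y_3-y_3y_2$ modulo $p^n$. So part 1 follows from (2). Part 2 follows from (2) and the identity $\nu(ab-ba)=4\det T(1,a,b)$. ∎

### 2.2. Local heights

Let $\mathbb T=\mathbb C[T_\ell,S_\ell^{\pm1}:\ell\notin S]$ be the spherical Hecke algebra. Let $T_m$, for $(m,N)=1$, be the usual operators. For $t\in\mathbb T$, let $Z_i[t]$ be the divisor on $X^2$ of the correspondence $P\mapsto(tP)x_i$.

The supports of $Z_1[t_1],Z_2[t_2],Z_3[t_3]$ have no common point. In $Y^2$, such a point would give three isogenies in a space of dimension at most two, contradicting Lemma 2(2). At the boundary, each cusp has a label in $\mathbb P^1(\mathbb Z/p^n)$, given by its toric part. The label is preserved by $\mathbb T$, so Lemma 2(1) applies. This boundary argument also works over $\mathbb Z[1/N]$.

Fix a prime $\ell_0\equiv1\bmod N$ and put $\eta=T_{\ell_0}-\ell_0-1$. This correspondence is symmetric, kills $\xi$ and every cusp, and is invertible on cusp forms. For every $P$, the divisor $\eta P$ has degree zero on each geometric component.

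Let $\langle\,,\rangle_v$ be Néron's local symbol, with singularity $-\log|\cdot|_v$. Define
$$g_{i,v}[t](P,Q)=\langle\eta tP,\ \eta Qx_i^{-1}\rangle_v .$$
These are the Green functions of $Z_i[\eta^2t]$ for the canonical metrics in (1). Let $I_v(t_1,t_2,t_3)$ be the local height of the three functions $g_{i,v}[t_i]$, in the sense of [Gu1]. Then
$$\prod_i\bar L(x_i\eta^2t_i)=\sum_vI_v(t_1,t_2,t_3).\tag{3}$$

For $\ell\notin S$, the model of $X$ is smooth and the Hecke correspondences are finite flat. Thus $I_\ell$ is the intersection number of the Zariski closures of the $Z_i[\eta^2t_i]$, multiplied by $\log\ell$.

## 3. Vanishing at the bad primes

Identify each $\sigma_i$ with its system of $\mathbb T$-eigenvalues.

**Proposition 3.** For $p\in S$ there is a finite set $\Sigma_p$ of eigensystems with the following property. If each $t_i$ vanishes on $\Sigma_p\smallsetminus\{\sigma_i\}$, then $I_p(t_1,t_2,t_3)=0$.

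In this section $\mathsf X$ is the Berkovich space of $X_{\mathbb C_p}$. Products are products of analytic spaces. Functions of points are extended linearly to divisors.

### 3.1. Local heights and uniformization

We use linear combinations of Green functions that come from models or from canonical metrics on abelian varieties. They have the following standard properties.

**(H1)** The local height $I$ is symmetric and trilinear. For model Green functions it is the intersection number on the model. If $u$ has zero divisor, then $I(u,g,g')=\int u\,c(g)c(g')$, where $c(g)c(g')$ is the Chambert-Loir measure [Gu1; BE, §8].

**(H2)** Locally, $g$ is a combination of logarithms of absolute values of meromorphic functions, plus a continuous potential. Define the germ of $c(g)$ to be the germ of this potential modulo the span of the $\log|f|$ with $f$ invertible. The measure $c(g)c(g')$ is the local Bedford–Taylor product of [CLD, §§5.6, 6.9]; see also [BE, §8]. So its germ depends bilinearly on the germs of $c(g)$ and $c(g')$, compatibly with local analytic isomorphisms.

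**(H3)** Locally, each potential is a continuous function of finitely many $|f_a|$, with the $f_a$ invertible and analytic. For model metrics this is immediate. For canonical metrics it follows from Raynaud uniformization, on which the potential is a model function plus a quadratic function of the tropicalization [Gu2, §4].

Let $B'$ be the definite quaternion algebra obtained from $B$ by switching the invariants at $p$ and $\infty$. Put $G'=B'^\times$ and $J=G'(\mathbb Q_p)$. The *basic locus* $\mathsf X^b$ is the open tube of the supersingular points if $p\nmid D$, and is all of $\mathsf X$ if $p\mid D$. By [RZ],
$$\mathsf X^b=G'(\mathbb Q)\backslash\mathcal M\times G'(\mathbb A_f^p)/U^p,$$
where $\mathcal M$ is the Lubin–Tate or Drinfeld space of level $U_p$.

The group $J$ acts properly on $\mathcal M$, commuting with $K_p/U_p$. The action is continuous: each affinoid is preserved by an open subgroup, which acts continuously on its ring of functions [F, §4.4].

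Consider the compact space $H=G'(\mathbb Q)\backslash G'(\mathbb A_f)/U^p$. For $h\in H$, define a local isomorphism
$$\iota_h:\mathcal M\to\mathsf X^b,\qquad\iota_h(z)=[h_pz,h^p].$$
Then $\iota_{hj}=\iota_h\circ j$ for $j\in J$, and $\mathbb T$ acts through the variable $h$. We also write $\iota_h$ for $\iota_h\times\mathrm{id}_{\mathsf X}$.

Choose a continuous $\kappa\geq0$ on $\mathcal M$ with $\int_J\kappa(jz)\,dj=1$ for all $z$. If $p\mid D$, the action is cocompact and we take $\kappa$ compactly supported. If $p\nmid D$, we take a multiple of the indicator function of the height zero part $\mathcal M^0$. For every finite measure $\mu$ on $\mathsf X^b\times\mathsf X$, unfolding gives
$$\int\mu=\int_H\Big(\int\kappa\,\iota_h^*\mu\Big)dh.\tag{4}$$

### 3.2. A Green function with thin support

Let $\mathcal X$ be a projective model over $\breve{\mathbb Z}_p$ on which $K/U$ acts. If $p\nmid D$, take the model with Drinfeld level structure, and let $\mathfrak a$ be the ideal of its supersingular points. If $p\mid D$, let $\mathfrak a=(p)$. With $\mathcal I$ the ideal of the diagonal, put
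$$\lambda(P)=-\log|\mathfrak a|(P),\qquad\delta_0(P,Q)=-\log|\mathcal I|(P,Q).$$
Then $\lambda>0$ exactly on $\mathsf X^b$, and $\delta_0$ satisfies the ultrametric inequality. Also, $\delta_0(P,Q)>\lambda(Q)$ implies $\lambda(P)=\lambda(Q)$.

If $p\mid D$, put $\delta=\delta_0$.

Suppose $p\nmid D$. The induced model of each geometric component is smooth away from the supersingular points. The irreducible components of its special fibre meet only at those points, and are labelled by $\mathbb P^1(\mathbb Z/p^n)$ [KM, §§10.9, 13.7; Ca, §9]. Prime-to-$p$ Hecke correspondences preserve the labels, and $K_p$ permutes them naturally.

After a finite extension of scalars, this model has a regular semistable modification that is an isomorphism away from the supersingular points [T]. Define $\delta$ like $\delta_0$, using this modification, with $\delta=0$ between different geometric components. The modification is dominated by the blow-up of an ideal containing some $\mathfrak a^k$. Therefore, on each geometric component,
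$$\delta_0(P,Q)-k\lambda(P)\le\delta(P,Q)\le\delta_0(P,Q).\tag{5}$$

In both cases, for an integer $M\ge2$, put
$$e(P,Q)=\max\{\delta(P,Q)-M\lambda(Q),\,0\}.$$
This is a model Green function for the diagonal.

**Lemma 4.** For $M$ large, there are no points $P_1,P_2,P_3$ in one prime-to-$S$ Hecke orbit, and no $Q$, such that $e(P_i,Qx_i^{-1})>0$ for all $i$.

*Proof.* Given such points, put $R=P_1x_1$, and write $y_i$ for $y_{i,p}$. There are then prime-to-$p$ Hecke translates $R_2,R_3$ of $R$ with
$$\delta_0(R,R_iy_i)>M\lambda(R)\qquad(i=2,3).\tag{6}$$

*Case 1: $R$ is not basic.* The points $R$ and $R_iy_i$ have the same reduction. So $y_2$ and $y_3$ fix the label of $R$, contradicting Lemma 2.

*Case 2: $p\nmid D$ and $R$ is basic.* Write $R=\iota_h(z)$ with $z\in\mathcal M^0$. The $R_i$ lie in the same residue tube as $R$. So $R_i=\iota_h(j_iz)$, with $j_i$ in the maximal compact subgroup $J^0$ of $J$.

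Let $(\mathcal R,\mathfrak m)$ be the deformation ring with generic fibre $\mathcal M^0$. Let $\mathfrak b(j_2,j_3)\subset\mathcal R$ be the ideal of the common fixed locus of $(j_2,y_2)$ and $(j_3,y_3)$. To contradict (6), it suffices to find $M$ with $\mathfrak b(j_2,j_3)\supset\mathfrak m^M$ for all $j_2,j_3\in J^0$.

First, $\mathfrak b$ is $\mathfrak m$-primary. Otherwise the fixed locus has a point over a complete discrete valuation ring whose generic point is not $\mathfrak m$. The corresponding formal group has two automorphisms acting on its level structure through $y_2$ and $y_3$.

* In characteristic zero, the endomorphism ring is commutative and the level structure is injective. So $y_2,y_3$ commute modulo $p^n$.
* In characteristic $p$, the generic fibre is ordinary. So $y_2,y_3$ both preserve the kernel of the level structure.

Both conclusions contradict Lemma 2.

Now suppose $\mathfrak b(j_2,j_3)\supset\mathfrak m^a$. Nearby pairs give the same ideal modulo $\mathfrak m^{a+1}$, so their ideals contain $\mathfrak m^a$ by Nakayama's lemma. Compactness of $J^0\times J^0$ gives a uniform $M$.

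*Case 3: $p\mid D$.* Suppose that no $M$ works. By cocompactness, a subsequence of counterexamples has the form $R=\iota_h(z_a)$, with $h$ fixed and the $z_a$ in one affinoid on which $\iota_h$ is an isomorphism onto its image. Any preimage under $\iota_h$ of a prime-to-$p$ Hecke translate of $\iota_h(z)$ lies in $Jz$. Hence there are $j_{i,a}\in J$ such that the distance from $j_{i,a}z_ay_i$ to $z_a$ tends to zero.

By properness we may assume $j_{i,a}\to j_i$. By continuity, the equations $j_2zy_2=z=j_3zy_3$ have arbitrarily good approximate solutions on an affinoid. By the Nullstellensatz they have a solution $z$.

The stabilizer in $\mathrm{GL}_2(\mathbb Q_p)$ of the image of $z$ in $\mathbb C_p\smallsetminus\mathbb Q_p$ is commutative, so $j_2$ and $j_3$ commute. Since $K_p/U_p$ acts freely on $\mathcal M(\mathbb C_p)$, the elements $y_2,y_3$ commute modulo $p^n$. This contradicts Lemma 2. ∎

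Fix such an $M$, and consider the continuous function
$$u(P,Q)=\langle\eta P,\eta Q\rangle_p-e(\eta^2P,Q).$$

**Lemma 5.** The function $u$ vanishes outside $\mathsf X^b\times\mathsf X$. There is an open subgroup $J_1\subset J$ such that $\iota_{hj}^*u=\iota_h^*u$ on $\mathrm{supp}(\kappa)\times\mathsf X$ for all $h\in H$ and $j\in J_1$.

*Proof.* If $p\mid D$, this follows from (H3), continuity of the action, and compactness.

Suppose $p\nmid D$. By density it suffices to consider $\mathbb C_p$-points. Let $r$ be the retraction to the dual graph of the semistable model. Néron's symbol is the bilinear extension of $\delta(P,Q)+\beta(rP,rQ)$, for a function $\beta$ on pairs of points of the graph.

If $P$ is not basic, all points of $T_{\ell_0}P$ have the same geometric component and label as $P$. Thus $r(\eta P)=0$. The projection formula on the smooth locus gives
$$\langle\eta P,\eta Q\rangle_p=\delta(\eta P,\eta Q)=\delta(\eta^2P,Q)=e(\eta^2P,Q).$$
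This proves the first assertion.

Let $P$ be basic, and choose a non-basic $Q_0$ in the component of $Q$. Then $\langle\eta P,\eta Q_0\rangle_p=0$, so $\langle\eta P,\eta Q\rangle_p=\langle\eta^2P,Q-Q_0\rangle_p$. Hence $u(P,Q)=u^0(\eta^2P,Q)$, where
$$u^0(P,Q)=\min\{\delta(P,Q),M\lambda(Q)\}+\beta(rP,rQ)-\beta(rP,rQ_0).$$

Choose $J_1\subset J^0$ acting trivially on $\mathcal R/\mathfrak m^{M+k}$ and on the set of geometric components. Let $P=\iota_h(z)$ and $P'=\iota_h(jz)$, with $z\in\mathcal M^0$ and $j\in J_1$. By (5), $\delta(P,P')\ge M\lambda(P)>\lambda(P)$. This has two consequences.

* We have $rP=rP'$. This is clear at a smooth point of the model. At a node with coordinates $s,t$, we have $\mathfrak a\subset(s,t)$. So the larger of $|s|,|t|$ takes the same value at $P$ and $P'$.
* The minimum in $u^0$ is the same for $P$ and $P'$. Indeed, if $\delta(P,Q)\ne\delta(P',Q)$, both are at least $M\lambda(P)$, and then $\lambda(Q)=\lambda(P)$.

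Thus $u^0(P,Q)=u^0(P',Q)$. ∎

### 3.3. Proof of Proposition 3

Let $\Sigma_p$ consist of the eigensystems occurring in $H^1(X)$ or in the functions on the finite set $H/J_1$. Both are semisimple $\mathbb T$-modules. Write $g_i=g_{i,p}[t_i]=e_i+u_i$, where
$$e_i(P,Q)=e(\eta^2t_iP,Qx_i^{-1}),\qquad u_i(P,Q)=u(t_iP,Qx_i^{-1}).$$

Expand the $e_i$ into double cosets. Each term is the Green function of an effective $\mathbb Q$-Cartier divisor on a normal model of $X^2$. By Lemma 4, three such divisors have no common point. So $I(e_1,e_2,e_3)=0$. By (H1), $I_p$ is the total mass of
$$\mu=u_1\,c(g_2)c(g_3)+u_2\,c(e_1)c(g_3)+u_3\,c(e_1)c(e_2).$$
By Lemma 5, this measure is concentrated on $\mathsf X^b\times\mathsf X$.

Fix a point of $\{\kappa>0\}\times\mathsf X$. Consider the germs at this point of $\iota_h^*u_i$, $\iota_h^*c(g_i)$ and $\iota_h^*c(e_i)$ as vector-valued functions of $h\in H$. We claim that they are locally constant $\mathbb T$-eigenfunctions with eigensystem $\sigma_i$.

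* For $u_i$, this follows from Lemma 5 and the hypothesis on $t_i$.
* For $c(g_i)$, local constancy follows from (H3) and continuity of the action. For $t\in\mathbb T$, the operator $(t-\sigma_i(t))t_i$ kills the Jacobian. Its canonical Green function is therefore a combination of locally constant functions and of functions $\log|f|$ with $f$ rational. So $(t-\sigma_i(t))c(g_i)=0$.
* Finally, $c(e_i)=c(g_i)-c(u_i)$.

Since $H$ is compact, these functions take finitely many values. By strong multiplicity one, their coordinates lie in the transfer of $\sigma_i$ to $G'$, and are zero if there is no transfer.

By (H2), the germ of $\int_H\iota_h^*\mu\,dh$ is a finite linear combination of germs of measures, with coefficients
$$\int_H\phi_1(h)\phi_2(h)\phi_3(h)\,dh,\qquad\phi_i\in\sigma_i .$$
These periods are $J$-invariant trilinear forms. Since $B'_p\not\simeq B_p$, they vanish by Prasad's theorem. So the averaged measure vanishes on $\{\kappa>0\}\times\mathsf X$, and (4) gives $I_p=0$. ∎

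## 4. The Eisenstein series and the good primes

For $p\in S$, define a function on $B_p^3$ by
$$\Phi_p(b)=\int_{K_p}\prod_i1_{x_iU_p}(b_ik)\,dk,\qquad\mathrm{vol}(K_p)=1 .$$
The Weil representation $\omega$ gives a section $\mathcal F_p(g)=\omega(g)\Phi_p(0)$ of the degenerate principal series of $\mathrm{Sp}_6(\mathbb Q_p)$ at $s=0$.

By Lemma 2(2), the Gram map is submersive on the support of $\Phi_p$. So the pushforward of $\Phi_p$ to $\mathrm{Sym}_3(\mathbb Q_p)$ is a Schwartz function. Up to a constant, its Fourier transform is $a\mapsto\mathcal F_p(wn(a))$, which therefore has compact support. Thus $\mathcal F_p$ is supported in the big cell.

Extend it to the section $\mathcal F_p(\cdot,s)$ that is supported in the big cell and whose values at $wn(a)$ are independent of $s$. For $\tau$ in the Siegel space with imaginary part $v$, define by continuation
$$\mathcal E(\tau,s)=\sum_{\gamma\in P(\mathbb Z)\backslash\mathrm{Sp}_6(\mathbb Z)}\frac{(\det v)^{s/2}\ \mathcal F_S(\gamma,s)}{\det(c_\gamma\tau+d_\gamma)^2\,|\det(c_\gamma\tau+d_\gamma)|^s}.$$
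Here $P$ is the Siegel parabolic. Let $\mathcal E'$ be the derivative at $s=0$.

Only the big cell contributes, so every Fourier coefficient $\mathcal E_T$ is a product of local Whittaker integrals. It vanishes identically unless $T$ is the Gram matrix of a point of $\mathrm{supp}\,\Phi_S$. In particular, there are no singular coefficients.

For nonsingular $T$, let $\mathrm{Diff}(T)$ be the set of primes at which $B_p$ does not represent $T$, together with $\infty$ if $T$ is not positive definite. This set is nonempty. For the $T$ that occur in $\mathcal E$, it is disjoint from $S$. Hence $\mathcal E'_T$ is the same as for the standard sections.

We use the following known theorem.

> **Arithmetic Siegel–Weil formula.** Consider a GSpin Shimura surface for $(B,\nu)$, with tautological bundle $\mathcal L$, and a nonsingular $T$. Let $w$ be $\infty$, or an odd prime at which the level and the Schwartz function are standard. The local arithmetic degree at $w$ of the special cycle of index $T$, with Kudla's Green current, is zero unless $\mathrm{Diff}(T)=\{w\}$. In that case it equals $-\frac12\deg(\mathcal L^2)\,\mathcal E'_T(\tau)\,e^{-2\pi i\,\mathrm{tr}(T\tau)}$, computed with the standard sections.

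See [GKe, LZ] for finite $w$, and [YZZ, BY, GaS] for $w=\infty$. The archimedean result in [BY] allows arbitrary level and noncompact surfaces. The constant is a universal multiple of the volume; it is written in the above form in [GaS, CZ].

We now translate this into our notation. Write points of $Y(\mathbb C)$ as $[z,g]$, with $z$ in the upper half-plane $\mathcal H$. For $b\in B_{\mathbb R}=M_2(\mathbb R)$ with $m\nu(b)>0$, put
$$R_m(b)=\frac m{\nu(b)}\cdot\frac{|b_{21}zz'+b_{22}z-b_{11}z'-b_{12}|^2}{2\,\mathrm{Im}z\,\mathrm{Im}z'}.$$
View Hecke operators as functions on $G(\mathbb A_f)$. For $m$ prime to $N$, of either sign, and $v>0$, define
$$\Xi_i[t](m,v)=\frac12\sum_{b\in B^\times,\ m\nu(b)>0}(x_itT_{|m|})(g^{-1}bg')\int_{2\pi vR_m(b)}^\infty e^{-a}\frac{da}a .$$
This is a Green function for $Z_i[tT_m]$ on $Y^2$ if $m>0$, and is smooth if $m<0$. For $t=1$ it is Kudla's Green function. We set $T_m=0$ for $m<0$.

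The surface $Y^2$ is a disjoint union of $\varphi(N)$ translates of one GSpin surface, by elements $(1,k)$ with $\nu(k)$ running over $(\mathbb Z/N)^\times$. On each translate, the $Z_i[T_m]$ are the special divisors attached to the corresponding right translates of the functions $1_{x_iU_S}$. The bundle $\mathcal L$ has weight $(1,1)$, so each translate has $\deg\mathcal L^2=d^2/(2\varphi(N))$. Summing over the translates produces the average $\Phi_S$ and the constant $-d^2/4$.

Restrict $\mathcal E'$ to $\mathcal H^3$. It has weight two in each variable for $\Gamma=\Gamma_1(N')$, where $N'$ is a power of $N$. The diamond operator $\langle\ell\rangle$ in $\tau_i$ replaces $x_i$ by $\ell^{-1}x_i$, as does $S_\ell$. The classical operator $T_\ell$ sends coefficients $a(m,v)$ to
$$a(\ell m,v/\ell)+\ell\,(\langle\ell\rangle a)(m/\ell,\ell v).$$
Since $T_\ell T_m=T_{\ell m}+\ell S_\ell T_{m/\ell}$, this agrees with the geometric action on both $Z_i$ and $\Xi_i$.

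Write $q^m=e^{2\pi i\sum m_i\tau_i}$ and $\Xi_i=\Xi_i[\eta^2t_i](m_i,v_i)$. Summing over all $T$ with diagonal $m=(m_1,m_2,m_3)$, we obtain
$$-\frac{d^2}4\,\mathcal E'\big|\textstyle\bigotimes_i\eta^2t_i=\displaystyle\sum_m\Big(\sum_{\ell\notin S}I_\ell\big((t_iT_{m_i})_i\big)+\int_{Y^2}\Xi_1*\Xi_2*\Xi_3\Big)q^m .\tag{7}$$
If $Z_i$ and $\Omega_i$ are the divisor and curvature of $\Xi_i$, the last integral means
$$\int_{Y^2}\Xi_1\Omega_2\Omega_3+\int_{Z_1}\Xi_2\Omega_3+\Xi_3(Z_1\cdot Z_2).\tag{8}$$
The divisors meet properly by Lemma 2. When there are cusps, the estimates in the next section show that (8), expanded over triples $b$, converges absolutely.

## 5. The archimedean place

Choose $t_i'\in\mathbb T$ vanishing on $\bigcup_{p\in S}\Sigma_p\smallsetminus\{\sigma_i\}$, with $\sigma_i(\eta^3t_i')=1$. Put $t_i=\eta t_i'$. Define the cusp forms
$$f_i^S=\sum_{(m,N)=1}\sigma_i(T_m)q^m,\qquad f^S=f_1^S\otimes f_2^S\otimes f_3^S .$$

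**Proposition 6.** The series
$$\mathcal D=\sum_m\Big(\int\Xi_1*\Xi_2*\Xi_3-I_\infty\big((t_iT_{m_i})_i\big)\Big)q^m$$
is modular of moderate growth, and is orthogonal to $f^S$.

*Proof.* Let $g_i=g_{i,\infty}[t_iT_m]$, with curvature $\omega_i$. The function $g_i$ is harmonic in each variable away from its divisor, and vanishes there when either variable is a cusp. The generating series of the $\omega_i$ is $f_i^S$ times a fixed smooth form on $X^2$.

Put $F_i=\Xi_i-g_i$. This function is smooth on $Y^2$, and $\Omega_i=\omega_i+dd^cF_i$. Define $F_i'$ in the same way using $t_i'$, so that $F_i(P,Q)=F_i'(\eta P,Q)$.

*Step 1: a formula for $F_i$.* On functions of $R=R_m(b)$, the hyperbolic Laplacian in $z$ is $\partial_R\,R(R+2m)\,\partial_R$. Hence
$$\Delta_z\Big(\frac12\int_{2\pi vR}^\infty e^{-a}\frac{da}a\Big)q^m=\Big(\pi v(R+2m)-\frac12\Big)e^{-2\pi vR}q^m=-i\,\partial_\tau\big(ve^{-2\pi vR}q^m\big).$$
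Therefore $\sum_m\Delta_zF_i'\,q^m=\partial_\tau\Theta_i$, where $\Theta_i(\tau;P,Q)$ is a linear combination of Siegel theta functions of weight zero.

Green's formula on the compact curve $X$, with a suitably normalized Green kernel $\mathsf G$, gives
$$\sum_mF_i(P,Q)\,q^m=\int_Y\mathsf G(\eta P,P')\,\partial_\tau\Theta_i(\tau;P',Q)\,dP'.\tag{9}$$
It applies at the cusps because $F_i'(\cdot,Q)$ extends continuously to $X$ and its Laplacian decreases rapidly, as Step 2 shows.

By Stokes' theorem, $\partial_\tau\Theta_i$ is orthogonal to holomorphic cusp forms of weight two. Given the bounds below, the series (9) is therefore modular and orthogonal to $f_i^S$.

*Step 2: estimates.* Let $y,y'$ be the heights of $P,Q$ in the cusps, and take $y=y'=1$ if $D>1$. Measure forms in the hyperbolic metric. Call a family $A(m,v)$ *moderate* if, for some $C$,
$$|A(m,v)q^m|\ll(v+v^{-1})^Ce^{-|m|v}(yy')^C.$$
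Call it *negligible* if, for every $k$, the same bound holds with $(yy')^{-k}$ in place of $(yy')^C$, where $C$ may depend on $k$.

If $D>1$, all our families are moderate by the usual theta estimates, and nothing more is needed. Suppose $D=1$. Cover $Y^2$ by products of Siegel sets, one for each pair of cusps. Work on one product, with both cusps moved to $\infty$.

The $b$ that occur lie in a fixed lattice, and $m/\nu(b)$ lies in a fixed finite set. Let $g_z\in\mathrm{SL}_2(\mathbb R)$ be upper triangular with $g_zi=z$. Then
$$R_m(b)+m=\frac m{2\nu(b)}\|g_z^{-1}bg_{z'}\|^2\ge|m|.$$
Since $\nu(b)\ne0$, this quantity is $\gg\max(y/y',y'/y)$. If $b_{21}\neq0$, it is $\gg yy'$.

It follows that $\Omega_i$ and $\partial_\tau\Theta_i$ are moderate, and decrease rapidly in $\max(y/y',y'/y)$. Also $|\mathsf G(P,P')|\ll y(P')+\log^+(1/\mathrm{dist}(P,P'))$. So $F_i$ is moderate, by (9).

There is an index $j$ for which every $b$ that occurs has $b_{21}\ne0$. Otherwise we would have three upper triangular matrices, whose Gram matrix is singular, contradicting Lemma 2(2). For this index $\Omega_j$ is negligible, and so are both Laplacians of $F_j$. The forms $\omega_i$ are always negligible.

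We claim that $F_j$ is negligible too. Suppose a function $w$ on a half-cylinder $y\ge y_0$ tends to zero at infinity and satisfies $|\Delta w|\le cy^{-k}$. Fourier expansion then gives
$$|w|\ll_k\Big(c+\sup_{y=y_0}|w|\Big)y^{-k}.$$
Now $F_j$ tends to zero at the cusp in each variable, because both $\Xi_j$ and $g_j$ do. Apply this estimate in whichever of $y,y'$ is larger. The claim follows. Interior elliptic estimates give the same bounds for $dF_i$ as for $F_i$.

*Step 3: change of Green functions.* We claim that
$$\int\Xi_1*\Xi_2*\Xi_3-\int g_1*g_2*g_3=\int_{Y^2}\big(F_1\Omega_2\Omega_3+\omega_1F_2\Omega_3+\omega_1\omega_2F_3\big).\tag{10}$$
On a compact surface this is the standard formula. If there are cusps, apply that formula on $X^2$ to $g_i+\rho F_i$. Here $\rho$ is a compactly supported cutoff on $Y^2$ with bounded hyperbolic derivatives. Let $\rho\to1$.

For fixed $m$ and $v$, the $L^1$ norms of the $\Xi_i$ on unit balls of $Y^2$, and of $\Xi_2$ on unit balls of $Z_1$, grow at most polynomially. Near each pair of cusps, every integrand in (8) and (10) has a rapidly decreasing factor of index $j$, or is integrated over a divisor missing that pair. So dominated convergence applies. A boundary point of $Z_1\cdot Z_2$ contributes nothing, because it is not on $Z_3$ and $g_3$ vanishes there. This proves (10).

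Sum (10) over $m$. By Step 2, the resulting integral converges absolutely and is polynomially bounded in the $v_i+v_i^{-1}$. So it is modular of moderate growth, and we may pair it with $f^S$ under the integral sign. The $i$-th term pairs to zero in the variable $\tau_i$, by Step 1. ∎

The operator $\eta^2t_i$ acts on $H^1(X)$ as the projector onto $\sigma_i$. Write $\Pi(x)$ for its restriction to $\Pi^U$. Equations (1), (3), (7) and Proposition 3 give
$$-\frac{d^2}4\,\mathcal E'\big|\textstyle\bigotimes_i\eta^2t_i=\mathrm{ht}(\Pi(x))\,f^S+\mathcal D .$$
Pair this with $f^S$. The Hecke operators are normal and $\bigotimes\eta^2t_i$ fixes $f^S$, so
$$\mathrm{ht}(\Pi(x))=-\frac{d^2}4\,c'(0),\qquad c(s)=\frac{\langle\mathcal E(\cdot,s)|_{\mathcal H^3},f^S\rangle}{\langle f^S,f^S\rangle}.\tag{11}$$

## 6. The spectral side

In this section $B$ may be any quaternion algebra whose discriminant $D$ is supported in $S$, definite or not. Each $\Phi_p$ may be any locally constant function on $K_p^3$ invariant under diagonal right translation. We extend $\mathcal F_p$ in $s$ either as above or as a standard section. Operators $\Pi(\Phi)$ are formed with $\mathrm{vol}(K_p)=1$.

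**Proposition 7.** We have
$$c(s)=\frac{L^S(\frac{s+1}2,\Pi)}{L^S(1,\Pi,\mathrm{Ad})}\,z(s),$$
where $z$ is holomorphic at $0$ and
$$z(0)=-\epsilon_B\,\frac{24^4\,\zeta^S(2)^2}{2\,\varphi(D)^4}\,\alpha(\Pi(\Phi_S)).$$
Here $\epsilon_B=1$ if $B$ is indefinite, and $\epsilon_B=-1$ if $B$ is definite.

*Proof. Step 1: unfolding.* Extend the sections to $\mathrm{GSp}_6$ with trivial central character. They are right invariant under $\mathrm{diag}(u1_3,1_3)$ for $u\in\widehat{\mathbb Z}^\times$, by the invariance of $\Phi_p$. Normalize Petersson products by the volume. The numerator of $c(s)$ is then a fixed multiple of Garrett's adelic integral, which equals [PSR]
$$Z_\infty(s)\,\frac{L^S(\frac{s+1}2,\Pi)}{\zeta^S(s+2)\zeta^S(2s+2)}\prod_{p\in S}Z_p(s).$$
The local integrals converge absolutely near $s=0$ [I, §2], and $Z_\infty$ is independent of our data. By Rankin–Selberg, the denominator of $c(s)$ is $L^S(1,\Pi,\mathrm{Ad})$ times a constant depending only on $S$.

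Put $a(t)=\mathrm{diag}(t,1)$. For $p\in S$, the Whittaker function $W_i$ of $f_i^S$ satisfies $W_i(a(t))=1_{\mathbb Z_p^\times}(t)$. We have
$$Z_p(0)=\int\mathcal F_p(g_0g)\prod_i\overline{W_i(g_i)}\,dg .$$
Here $g$ runs over triples in $\mathrm{GL}_2(\mathbb Q_p)$ with equal determinants, modulo the centre and the group $N_0=\{(n(b_i)):\sum b_i=0\}$. The element $g_0$ represents the open orbit.

*Step 2: the local integral.* In this step, use the self-dual measure $dx$ on $B_p$ and the measure $dx/|\nu x|^2$ on $B_p^\times$. Write $\doteq$ for equality up to a nonzero constant depending only on $p$. Let $\gamma=1$ if $B_p$ is split, and $\gamma=-1$ otherwise. By linearity we may compute with $\Phi_p=\phi_1\otimes\phi_2\otimes\phi_3$.

For $g\in\mathrm{SL}_2^3$ we have $\mathcal F_p(g_0g)=\gamma\int_{B_p}\omega(g)\Phi_p(y,y,y)\,dy$. On the coset $a(t)\mathrm{SL}_2^3$, integration over the unipotent triples modulo $N_0$ imposes $\nu(y)=t$. As in [I, §5], this gives
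$$Z_p(0)\doteq\gamma\int_{B_p^\times/\mathbb Q_p^\times}\prod_i\Psi_i(y)\,dy,\qquad\Psi_i(y)=\int_{n(\mathbb Q_p)\backslash\mathrm{SL}_2}\omega(g)\phi_i(y)\,\overline{W_i(a(\nu y)g)}\,dg .$$
Temperedness gives $\Psi_i(y)\ll\|y\|^{-1+\epsilon}$ on each set $\nu(y)=t$, also with absolute values inside the integral. This justifies the interchange of integrals.

Drop the index $i$. We claim that
$$\Psi(y)\doteq\mathrm{tr}\big(\sigma(y)^{-1}\sigma(\phi)\big).\tag{12}$$
Let $j$ be the Bessel function of the generic representation of $\mathrm{GL}_2(\mathbb Q_p)$. For $g$ in the big cell and $W$ with compactly supported Kirillov function,
$$W(g)=\int j(g\,a(r)^{-1})\,W(a(r))\,d^\times r\tag{13}$$
by [So, §4]. Put $j(u,n)=j\left(\begin{smallmatrix}0&-un\\u^{-1}&0\end{smallmatrix}\right)$. It is $O(|u|^{1-\epsilon})$ as $u\to0$.

Consider a test function supported where the lower left entry is a unit. Formula (13) gives the kernel of its finite rank operator in the Kirillov model. Integrating the kernel along the diagonal shows that the character, as a distribution in the trace $t$ and determinant $n$, is
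$$\chi(t,n)=\lim_k\chi_k(t,n),\qquad\chi_k(t,n)=\int_{|u|\le p^k}\psi(ut)\,j(u,n)\,d^\times u .$$
Here $\psi$ is the standard additive character. It follows that $\chi_k$ is the average of $\chi$ over $t+p^k\mathbb Z_p$. Locally $\chi\ll|t^2-4n|^{-1/2}$, so the convergence holds in $L^1_{\rm loc}$.

Now compute $\Psi$ on the big cell $g=\mathrm{diag}(u,u^{-1})\,w\,n(b)$, where $dg\doteq|u|^{-2}d^\times u\,db$ and
$$\omega(g)\phi(y)=\gamma|u|^2\int\phi(x)\,\psi\big(b\nu(x)-u\,\mathrm{tr}(\bar yx)\big)\,dx.$$
Insert (13). Integration over $b$ imposes $r=\nu(x)$. Replacing $u$ by $u/\nu(x)$ gives
$$\Psi(y)\doteq\gamma\lim_k\int\phi(x)\,\overline{\chi_k\big(\mathrm{tr}(x^{-1}y),\nu(x^{-1}y)\big)}\,dx .$$
The pushforward of $\phi(x)\,dx$ under this trace and norm map has bounded density, so we may pass to the limit. By Jacquet–Langlands, $\gamma\chi$ is the character of $\sigma$ on $B_p^\times$. This proves (12).

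The self-dual volume of $K_p$ is $(1-p^{-1})(1-p^{-2})$ in the split case, and $p^{-1}(1-p^{-2})$ otherwise. The ratio of the second to the first is $1/(p-1)$. Converting the four integrations over $B_p^\times$ back to our measures gives
$$z(0)=A_S\,\epsilon_B\,\varphi(D)^{-4}\,\alpha(\Pi(\Phi_S)),$$
where $A_S$ depends only on $S$.

*Step 3: the constant.* One example determines $A_S$. Take $B$ definite of discriminant $D=11$, take $\Phi_S=1_{K_S^3}$, and let each $\sigma_i$ be attached to the newform of level $11$.

The class set of $B$ has mass $\varphi(D)/24$. It has two points, of probabilities $3/5$ and $2/5$. The cuspidal unit vector is $\phi=(2,-3)/\sqrt6$, and $\int\phi^3\ne0$.

The prime-to-$S$ theta series of a pair of classes $P,Q$ is the generating series of the Brandt matrices. It equals
$$\frac{24}{\varphi(D)}\,\phi(P)\phi(Q)\,f_1^S+\text{an Eisenstein series}.$$
By the Siegel–Weil formula [KR], $\mathcal E(\cdot,0)|_{\mathcal H^3}$ is twice the average over $(P,Q)$ of the product of three such series. Hence $c(0)=2\,(24/\varphi(D))^3\,|\int\phi^3|^2$.

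In our measures, the central value formula [GK, §11; I, Theorem 1.1] reads
$$\Big|\int\phi^3\Big|^2=\frac14\cdot\frac{24}{\varphi(D)}\cdot\frac{\zeta^S(2)^2L^S(\frac12,\Pi)}{L^S(1,\Pi,\mathrm{Ad})}\,\alpha(\Pi(\Phi_S)).$$
Here $24/\varphi(D)$ is the Tamagawa volume of the image of $B_\infty^\times K$ in the adjoint group. Ichino's factor $1/8$ becomes $1/4$ for probability measures. Comparing the two expressions gives $A_S=-24^4\zeta^S(2)^2/2$. ∎

**Proof of Theorem A.** For the functions $\Phi_p$ of §4,
$$\alpha(\Pi(\Phi_S))=[K:U]^{-3}\alpha(\Pi(x)),\qquad[K:U]=12d/\varphi(D).$$
The functional equation gives $L^S(\frac12,\Pi)=0$. So (11) and Proposition 7 yield
$$\mathrm{ht}(\Pi(x))=\frac{d^2}4\cdot\frac12\cdot\frac{24^4}{2\varphi(D)^4}\Big(\frac{\varphi(D)}{12d}\Big)^3\frac{\zeta^S(2)^2(L^S)'(\frac12,\Pi)}{L^S(1,\Pi,\mathrm{Ad})}\,\alpha(\Pi(x)).$$
The numerical factor equals $12/(\varphi(D)d)$. Since $\alpha(\Pi(x))\ne0$, the theorem follows by §2.1. ∎

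## 7. Applications

**Proof of Corollary B.** Take $S=\{p\mid N\}$, take $U$ of Eichler level, and let $t$ be the identity of the line $\Pi^U$. Then $\mathrm{ht}(t)=\langle\Delta_F,\Delta_F\rangle$ and $d_U=\frac16\prod_{p\mid N}(p+\varepsilon_p)$. For $p\mid N$,
$$L_p(\tfrac12,\Pi)^{-1}=(1+\varepsilon_pp^{-1})^2(1+\varepsilon_pp^{-2}),\qquad L_p(1,\sigma_i,\mathrm{Ad})^{-1}=1-p^{-2}.$$

If $p\mid D$, the diagonal acts trivially on $\Pi_p$, so $\alpha_p=2$. If $p\mid N/D$, the Iwahori matrix coefficient of the Steinberg representation is $(-p)^{-\mathrm{length}}$ on the affine Weyl group. Summing over the extended affine Weyl group gives
$$\alpha_p=\frac2{p+1}\cdot\frac{1-p^{-2}}{1+p^{-2}}.$$
In both cases, $p$ contributes $2/p^2$ to Theorem A. Thus
$$\langle\Delta_F,\Delta_F\rangle=\frac{2\pi^4\,2^r}{N^2}\cdot\frac{L'(F,2)}{\prod_iL_{\rm fin}(1,\sigma_i,\mathrm{Ad})}.$$
Now use the Rankin–Selberg identity $\|\omega_{f_i}\|^2=N\,L_{\rm fin}(1,\sigma_i,\mathrm{Ad})/\pi$. ∎

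**Proof of Corollary C.** The curves are modular, and a simple zero forces the sign $-1$. By Theorem A, $\mathrm{ht}(t)\ne0$ for some $U$ and $t$. The element $t$ is a linear combination of tensor products of endomorphisms that factor through the $A_i$. So the image of $\Delta_U$ under some product of modular parametrizations $X_U^3\to A_1\times A_2\times A_3$ is not torsion. ∎

**Proof of Theorem D.** The Tunnell–Saito local sign of $(f,\chi)$ is $+1$ at infinity, so it is $-1$ at an odd number of primes. Let $B_0$ be the definite quaternion algebra ramified at these primes. Then $E$ embeds in $B_0$, and $\sigma_f$ transfers to $B_0^\times$.

Take a form in the transfer that is nonzero at the identity. Its restriction to the compact group $\mathbb A_E^\times/E^\times\mathbb A^\times E_\infty^\times$ is nonzero. It therefore has a nonzero period against some finite order character $\mu$ of this group. By Waldspurger's formula [W], $L(\frac12,f,\mu)\ne0$.

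The character $\chi/\mu$ is trivial on $\mathbb A^\times$. By Hilbert 90, it equals $\psi_3/\psi_3^c$ for a Hecke character $\psi_3$ with infinity type $\bar z/|z|$. Put $\psi_2=\chi/\psi_3$. Then $\psi_2\psi_3=\chi$ and $\psi_2\psi_3^c=\mu$.

The theta series $\sigma_2,\sigma_3$ of $\psi_2,\psi_3$ have weight two and mutually inverse central characters. Moreover
$$L(s,\Pi)=L(s,f,\chi)\,L(s,f,\mu).$$
This has sign $-1$, and Theorem A gives the formula.

The abelian varieties attached to $\sigma_2,\sigma_3$ are geometrically isogenous to powers of an elliptic curve with CM by $E=\mathbb Q(\sqrt e)$. The involution $(\sqrt e\otimes\sqrt e)/e$ is defined over $\mathbb Q$. It splits the Chow motive $M(\sigma_2)\otimes M(\sigma_3)$ into two parts:

* the motive $M(\chi)$, of Hodge types $(2,0)$ and $(0,2)$;
* a Tate twist of the Artin motive of $\mathrm{Ind}\,\mu$.

After tensoring with $M(f)$, the Chow group of the second part is the $\mu$-part of the Mordell–Weil group of the abelian variety of $f$. If $f$ has no CM, this vanishes because $L(\frac12,f,\mu)\ne0$, by Nekovář's extension [N] of the theorem of Bertolini and Darmon. So $t\Delta_U$ lies in the first part. If $L'(\frac12,f,\chi)\ne0$ and $\alpha(t)\ne0$, its height is nonzero, so the class is nonzero. ∎
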